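\documentclass[11pt]{scrartcl}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\kk}{{\bf k}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fY}{{\mathfrak Y}}
\newcommand{\fW}{{\mathfrak W}}
\newcommand{\gog}{{\mathfrak g}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\RG}{{R\Gamma}}
\newcommand{\Rlim}{{R\varprojlim}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
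\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\title{On the integration of the Lie algebroid of a derived self-intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent{\bf Abstract.}
Let $X$ be a smooth projective subvariety of a smooth quasi-projective variety $Y$, with normal bundle $N$.
Representations of the Lie algebroid $N[-1]$ are vector bundles on the formal neighborhood of $X$.
We prove that if $N$ is ample and the dimension of $X$ exceeds its codimension, then every such bundle comes from a Zariski neighborhood of $X$.
This is Grothendieck's effective Lefschetz condition, which Faltings established in the same range when $Y$ is a projective space. The range is optimal.
The theorem extends to perfect complexes, formal subschemes and maps to quotient stacks.
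\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper is about the passage from the formal neighborhood of a subvariety to an actual neighborhood.
Let $X\hookrightarrow Y$ be a closed embedding of smooth varieties, with normal bundle $N$ and formal neighborhood $\fY$.
Generalizing Kapranov's work on the diagonal \cite{Ka}, Calaque, C\u ald\u araru and Tu \cite{CCT} showed that the derived self-intersection $X\times^h_YX$ is a groupoid with Lie algebroid $N[-1]$, and that the Chevalley--Eilenberg algebra of this Lie algebroid is the structure sheaf of $\fY$.
In their dictionary a representation of $N[-1]$ is a vector bundle on $\fY$, and Lie algebroid cohomology is the cohomology of $\fY$.

Classical Lie theory also has a way back, from infinitesimal objects to global ones.
If the source fibers of a Lie groupoid are simply connected, then representations of its Lie algebroid integrate.
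If they are $v$-connected, then the van Est map is bijective in degrees at most $v$ and injective in degree $v+1$ (see \cite{Cr}).
We prove the analogous statements for an embedding with ample normal bundle.
To \emph{integrate} an object on $\fY$ will mean to extend it to a Zariski neighborhood of $X$ in $Y$.
The role of the connectivity is played by the virtual dimension of the derived self-intersection,
$$
v:=\dim X-\operatorname{codim}X\,.
$$

\subsection{Divisors and projective space (after A.~Grothendieck and G.~Faltings)}

The question has a long history under another name.
Grothendieck \cite{SGA2} says that $(Y,X)$ satisfies the \emph{effective Lefschetz condition} $\mathrm{Leff}(Y,X)$ if completion is an equivalence from vector bundles defined near $X$ to vector bundles on $\fY$.
His Lefschetz theorems for fundamental groups and Picard groups rest on this condition.

\subsubsection*{When is the effective Lefschetz condition known to hold?}

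Grothendieck proved it for ample divisors of dimension at least $2$.
The result extends to complete intersections of ample divisors, see \cite[Chapter IV]{H2} and \cite{Ra}.
Faltings \cite[Corollary 5]{F1} (see also \cite[Theorem 2.12]{BR}) proved that formal vector bundles are algebraic along every irreducible $X\subset\PP^n$ with $v\geq1$.
Related results for homogeneous spaces are in \cite{F2}.
These theorems use either the equations of $X$ or the homogeneity of $Y$.

\subsubsection*{What is known if only the normal bundle is ample?}

Griffiths \cite{Gr} studied the problem of extending bundles from $X$ to $Y$, and showed that positivity of $N$ leaves only finitely many infinitesimal obstructions.
Hartshorne \cite{H1} proved that the cohomology of a vector bundle on $\fY$ is finite dimensional below degree $\dim X$, and that formal meromorphic functions are algebraic; see \cite{Gi,Ha} for later developments.
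For the smaller class of ample subvarieties, Ottem \cite{O} compares the cohomology of $Y$, $\fY$ and $X$, and de Fernex and Lau \cite{dFL} study Picard groups.
We know of no earlier theorem that algebraizes formal bundles in higher codimension from the ampleness of $N$ alone.

\subsection{The general case of an ample normal bundle (this paper)}

Let $Y$ be a smooth connected quasi-projective variety over an algebraically closed field of characteristic zero.
Let $X\subset Y$ be a projective local complete intersection of pure codimension $r\geq 1$ and dimension $m$, \emph{with ample normal bundle}, so that $v=m-r$.
The letter $U$ always denotes a Zariski open subset of $Y$ containing $X$.

\subsubsection*{Do the representations of the Lie algebroid integrate?}

They do as soon as the derived self-intersection has positive virtual dimension. This is our main result.

\begin{thm}\label{thm:main}
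Assume $v\geq1$. Then $\mathrm{Leff}(Y,X)$ holds: completion is an equivalence of categories
$$
\varinjlim_U\,\{\text{vector bundles on }U\}\ \tilde\longrightarrow\ \{\text{vector bundles on }\fY\}\,.
$$
More generally, for $0\leq a<v$, the same is true for perfect complexes of Tor-amplitude in $[-a,0]$.
In particular every coherent sheaf on $\fY$ of local projective dimension less than $v$ is algebraic.
\end{thm}

The conclusion can fail for every pair $(m,r)$ with $1\leq m\leq r$ (Example \ref{exa:sharp}).
A smooth subvariety of $\PP^n$ has ample normal bundle, so for such subvarieties we recover Faltings's theorem in characteristic zero with the same bound.
His theorem also allows arbitrary singularities and positive characteristic, which we do not treat.

\subsubsection*{What is the cohomology of the Lie algebroid?}

The proof of Theorem \ref{thm:main} uses the following statement of van Est type.

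\begin{thm}\label{thm:vanest}
Assume $v\geq0$, and let $E$ be a vector bundle on a neighborhood of $X$. Then
$$
\varinjlim_U H^i(U,E)\longrightarrow H^i(\fY,\widehat E)
$$
is bijective for $i\leq v$ and injective for $i=v+1$.
\end{thm}

\subsubsection*{Do morphisms and subalgebroids integrate?}

Morphisms do, even when the target is a stack. Subalgebroids do if their corank is at most $v$.

\begin{thm}\label{thm:maps}
Assume $v\geq 1$.
\begin{enumerate}[(i)]
\item Let $\cS=[W/\GL_\rho]$ with $W$ quasi-affine of finite type. Then $\varinjlim_U\cS(U)\to\cS(\fY)$ is an equivalence of groupoids.
\item Every Cohen--Macaulay closed formal subscheme of $\fY$ of pure codimension $c$, with $1\leq c\leq v$, is the completion of a closed subscheme of some $U$.
\end{enumerate}
\end{thm}

The stacks in (i) are those of finite type with affine stabilizers and the resolution property \cite{T,Gs}.
They include quasi-projective schemes, classifying stacks of affine algebraic groups, and moduli stacks of stable curves.
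In (ii) nothing is assumed about the normal bundle of $X$ inside the formal subscheme.

As a consequence, finitely many infinitesimal obstructions decide whether $X$ has a Zariski tubular neighborhood and, if $m\geq3$, whether a given bundle on $X$ extends to a Zariski neighborhood (Corollaries \ref{cor:tubular} and \ref{cor:ext}).
The second statement solves the algebraic form of Griffiths's extension problem for bundles in this range.

\subsubsection*{Why does the self-intersection govern integration?}

To find sections of a formal bundle $\cE$, we write the identity of $\cE$ locally as a sum of products of twisted global sections of $\cE$ and of $\cE^\vee$.
This is a K\"unneth formula for the self-intersection of $\fY$.
Its error terms are products of two cohomology classes of degree at least $m$, lowered by a Koszul complex of length $\dim Y$, so they start in degree $2m-\dim Y=v$.

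Reduction to the diagonal is also the mechanism behind the theorems of Faltings and of Fulton and Hansen \cite{FH} for $\PP^n$.
On a general $Y$ the diagonal has no short Koszul resolution.
We therefore form the self-intersection over $\PP^n$, by means of a finite projection, and split off the diagonal with an element of Noether's different.
Ampleness enters only through Hartshorne's finiteness argument, recalled in Lemma \ref{lem:finite}.

\subsection{Plan of the paper}

Section \ref{sec:formal} sets up the dictionary and attaches to a formal complex a truncated module of twisted sections.
Section \ref{sec:kunneth} proves the K\"unneth formula for these modules.
Theorems \ref{thm:vanest} and \ref{thm:main} are deduced from it in Section \ref{sec:integration}.
Section \ref{sec:appl} contains the proof of Theorem \ref{thm:maps} and the applications.

\subsection{Notation}

The base field $\kk$ is algebraically closed of characteristic zero. The pair $(Y,X)$ is as above, $X$ is nonempty, and $n=m+r=\dim Y$.
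We write $\cI$ for the ideal of $X$, $X_j$ for the subscheme defined by $\cI^{j+1}$, and $\widehat E$ for the pullback of $E$ to $\fY$.

\medskip
\noindent We fix an embedding of $Y$ in a projective space, with closure $Z$, and let $A$ be the homogeneous coordinate ring of $Z$. The variety $Z$ may be singular outside $Y$.

\medskip
\noindent Tensor products and duals are derived. We work in derived $\infty$-categories, or equivalently with functorial resolutions, so that cones and inverse limits are functorial.

\medskip
\noindent A complex $M$ of graded modules has a cohomological \emph{degree} and an internal \emph{weight}. Its part of weight $w$ is $M_w$, and $M_{\geq w}$ is the subcomplex of weights at least $w$. Limits are taken weight by weight.

\section{The formal neighborhood and its twisted sections}\label{sec:formal}

In this section we explain how the Lie theoretic statements translate into formal geometry, and we introduce the complexes on $Z$ that will serve to integrate formal objects.

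\subsection{Short review of representations}

Suppose for this paragraph that $X$ is smooth, and let $\gog$ be the dg-Lie algebroid of \cite{CCT} representing $N[-1]$.
By \cite[Section 2.3]{CCT} there is a quasi-isomorphism of sheaves of dg-algebras $C^*(\gog)\to\cO_\fY$.
By a \emph{representation} of $\gog$ we mean an object of the derived category of $C^*(\gog)$-modules which is locally free of finite rank. Its \emph{cohomology} is its hypercohomology.
Extension of scalars identifies representations with vector bundles on $\fY$ and preserves cohomology.
From now on we work directly on $\fY$, and $X$ may be singular.

A complex $\cF$ on $\fY$ is \emph{perfect} if it is locally isomorphic to a bounded complex of finite free modules.
It has \emph{amplitude} $\geq-a$, or in $[-a,0]$, if these local complexes can be chosen in the corresponding degrees.
We put $\cF_j=\cF\otimes\cO_{X_j}$. Then
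$$
\RG(\fY,\cF)=\Rlim_j\RG(X_j,\cF_j)\,,
$$
and since $X$ is a local complete intersection there are distinguished triangles
\begin{equation}\label{eq:triangle}
\cF_0\otimes\bS^jN^\vee\longrightarrow\cF_j\longrightarrow\cF_{j-1}\overset{+1}{\longrightarrow}\,.
\end{equation}
For a closed point $x\in X$, the ring $\cO_{\fY,x}$ is a regular local ring, faithfully flat over $\cO_{Y,x}$.

\subsection{Recollection on finiteness}

The following is Hartshorne's argument \cite{H1}, with some uniformity in the twist.

\begin{lem}\label{lem:finite}
\begin{enumerate}[(i)]
\item Let $K$ be a perfect complex on $X$ of amplitude $\geq-a$, and let $d_0$ be an integer. For all but finitely many pairs $(j,d)$ with $j\geq0$ and $d\leq d_0$, we have
$$
H^i\big(X,K\otimes\bS^jN^\vee(d)\big)=0\qquad\text{for all }i<m-a\,.
$$
\item Let $\cF$ be a perfect complex on $\fY$ of amplitude $\geq-a$, and let $i<m-a$. Then $H^i(\fY,\cF(d))$ is finite dimensional for every $d$, and zero for $d\ll0$.
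\end{enumerate}
\end{lem}

\begin{proof}
In characteristic zero the dual of $\bS^jN^\vee$ is $\bS^jN$.
By Serre duality the group in (i) is therefore dual to $H^{m-i}(X,K^\vee\otimes\omega_X\otimes\bS^jN(-d))$.
The complex $K^\vee\otimes\omega_X$ has coherent cohomology sheaves in degrees $\leq a$.
So it suffices to show that, for a coherent sheaf $G$, the higher cohomology of $G\otimes\bS^jN(-d)$ vanishes for all but finitely many of the pairs $(j,d)$.

Since $N$ is ample, for $j\gg0$ we have $H^p(X,G\otimes\bS^jN(-d_0-p))=0$ for all $p>0$.
Thus $G\otimes\bS^jN$ is $(-d_0)$-regular in the sense of Castelnuovo and Mumford, which gives the vanishing for all $d\leq d_0$.
For each of the finitely many remaining values of $j$ we apply Serre's vanishing theorem. This proves (i).

By the Mittag-Leffler condition, $H^i(\fY,\cF(d))=\varprojlim H^i(X_j,\cF_j(d))$.
By (i) and \eqref{eq:triangle}, the transition maps are injective for $j\gg0$, and all the terms vanish if $d\ll0$. This proves (ii).
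\end{proof}

\subsection{The truncated module of twisted sections}

Let $\cF$ be a perfect complex on $\fY$ of amplitude $\geq-a$. We define complexes of graded $A$-modules
$$
\Gamma_*\cF=\bigoplus_{d\in\mathbb Z}\RG(\fY,\cF(d))\,,\qquad T\cF=\tau^{<m-a}\,\Gamma_*\cF\,.
$$
The truncation depends on the bound $a$, which we take to be $0$ whenever the amplitude is $\geq 0$.
By Lemma \ref{lem:finite}, $T\cF$ has finite dimensional cohomology in each weight and is acyclic in very negative weights.
We define $\Gamma_*\cF_j$ in the same way on $X_j$, so that $\Gamma_*\cF=\Rlim\,\Gamma_*\cF_j$.

We denote by $\Psi\cF$ and $\Phi\cF$ the quasi-coherent complexes on $Z$ associated with $\Gamma_*\cF$ and $T\cF$.
Thus $\Phi\cF=\tau^{<m-a}\Psi\cF$.
There is a unit $\cO_Z\to\Psi\cO_\fY$, and there are cup products $\Psi\cF\otimes\Psi\cG\to\Psi(\cF\otimes\cG)$.

Let $x\in X$ be a closed point. Taking germs gives a map $\Gamma_*\cF\to\bigoplus_d\cF(d)_x$.
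Homogeneous elements of $A$ that do not vanish at $x$ act invertibly on the target, so we obtain an $\cO_{Y,x}$-linear \emph{evaluation map}
\begin{equation}\label{eq:eval}
\epsilon:(\Psi\cF)_x\longrightarrow\cF_x\,.
\end{equation}
It is compatible with units and cup products.

\begin{lem}\label{lem:local}
\begin{enumerate}[(i)]
\item Let $g_1,\dots,g_l\in A$ be homogeneous elements without a common zero on $X$. Then their Koszul complexes with coefficients in $\Gamma_*\cF$ and in $\Gamma_*\cF_j$ are acyclic.
\item For every $U$ and every $d$ we have $\RG(U,\Psi\cF(d))\cong\RG(\fY,\cF(d))$.
\end{enumerate}
\end{lem}

\begin{proof}
The Koszul complex of the $g_i$ is an exact complex of vector bundles on $\fY$, which gives (i).

For (ii), choose the $g_i$ of positive weight so that $U$ is the union of the open sets $\{g_i\neq0\}$ in $Z$.
Then $\bigoplus_d\RG(U,\Psi\cF(d))$ is the \v Cech complex of $\Gamma_*\cF$ with respect to the $g_i$.
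The fiber of the map from $\Gamma_*\cF$ to this \v Cech complex is the colimit over $t$ of the Koszul complexes of $g_1^t,\dots,g_l^t$. These are acyclic by (i).
\end{proof}

\section{A K\"unneth formula}\label{sec:kunneth}

Throughout this section $\cF$ and $\cG$ are perfect complexes on $\fY$, of amplitudes $\geq-a$ and $\geq-a'$. Our goal is the following statement.

\begin{thm}\label{thm:kunneth}
At every closed point $y\in Y$, the cone of the cup product
$$
(\Phi\cF)_y\otimes_{\cO_{Y,y}}(\Phi\cG)_y\longrightarrow\Psi(\cF\otimes\cG)_y
$$
has no cohomology in degrees less than $s:=v-a-a'$.
In other words, this map is bijective on $H^i$ for $i<s$ and injective on $H^s$.
\end{thm}

We first prove a version over a polynomial ring, and then pass to $Y$.

\subsection{Recollection on towers}

A \emph{tower} is an inverse system $D=(D^{(j)})_{j\geq0}$ of complexes of vector spaces.
We call it \emph{finite} if each $D^{(j)}$ has finite dimensional cohomology, lying in a bounded range of degrees independent of $j$.
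In this case $H^i(\Rlim D)=\varprojlim H^i(D^{(j)})$.
This limit vanishes if and only if the system $H^i(D^{(j)})$ is pro-zero, meaning that each term receives the zero map from a later one.
We write $D\geq s$ if this happens for all $i<s$.
A single complex is regarded as a constant tower.

The condition $D\geq s$ is stable under extensions, and it implies $D[p]\geq s-p$.
Moreover, for finite towers,
\begin{equation}\label{eq:tensor}
D\geq s\ \text{ and }\ D'\geq s'\quad\Longrightarrow\quad D\otimes_\kk D'\geq s+s'\,,
\end{equation}
where the tensor product is taken level by level.
Indeed, for $i<s+s'$ the system $H^i(D\otimes D')$ is a finite sum of systems $H^p(D)\otimes H^q(D')$, each having a pro-zero factor.

Let $P=\kk[x_0,\dots,x_n]$, with the $x_i$ in weight $1$, and let $M$ be a tower of complexes of graded $P$-modules.
We put $\overline M=\kk\otimes_PM$.
By the Koszul resolution, $\overline M_w$ has a finite filtration with graded pieces
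\begin{equation}\label{eq:koszul}
\textstyle\bigwedge^pP_1\otimes_\kk M_{w-p}[p]\,,\qquad 0\leq p\leq n+1\,.
\end{equation}
We call $M$ \emph{admissible} if every $M_w$ is a finite tower, and $M_w$ is acyclic at all levels for $w\ll0$.
We write $M\geq s$ if $M_w\geq s$ for all $w$.

\begin{lem}\label{lem:tor}
If $M$ and $M'$ are admissible, $\overline M\geq s$ and $M'\geq s'$, then $M\otimes_PM'$ is admissible and $M\otimes_PM'\geq s+s'$.
\end{lem}

\begin{proof}
Filter $M'$ by the subcomplexes $M'_{\geq b}$. The $x_i$ act by zero on the graded pieces.
Hence $(M\otimes_PM')_d$ has a filtration with graded pieces $\overline M_{d-b}\otimes_\kk M'_b$.
This filtration is finite, because the weights of $M$ and $M'$ are bounded below. We conclude by \eqref{eq:tensor}.
\end{proof}

\subsection{The self-intersection over projective space}

Choose $x_0,\dots,x_n\in A_1$ without a common zero on $Z$.
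Then $A$ is a finite module over the polynomial ring $P=\kk[x_0,\dots,x_n]$.
We consider the towers
$$
M=(\Gamma_*\cF_j)_j\,,\qquad M'=(\Gamma_*\cG_j)_j\,,
$$
and we abbreviate $T=T\cF$, $T'=T\cG$. There are natural maps $T\to M$ and $T'\to M'$.
Geometrically, $M\otimes_PM'$ computes cohomology on the derived fiber products $X_j\times^h_{\PP^n}X_j$.

\begin{prop}\label{prop:poly}
In each weight, the cone of $T\otimes_PT'\to M\otimes_PM'$ is a finite tower and is $\geq s$.
\end{prop}

\begin{proof}
Put $\delta=m-a$ and $\delta'=m-a'$, so that $s=\delta+\delta'-n$. Fix a weight $d$.
By Lemma \ref{lem:finite} we can choose an integer $e$ such that
\begin{equation}\label{eq:e}
2e+n\leq d\,,\qquad\text{and $T$, $T'$ are acyclic in weights }\leq e+n\,.
\end{equation}
Let $L=M_{\geq e}$. Since $T_{\geq e}\to T$ is a quasi-isomorphism, the map $T\to M$ lifts to a map $T\to L$. Let $Q$ be its cone.
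The towers $T$, $L$ and $Q$ are admissible.
We define $L'$ and $Q'$ in the same way. The next lemma applies to them as well, with $\delta'$ in place of $\delta$.

\begin{lem}\label{lem:bounds}
We have $Q\geq\delta$, $\overline L\geq\delta-n$ and $\overline T\geq\delta-n$.
Moreover $\overline L$ is acyclic, at all levels, in weights greater than $e+n$.
\end{lem}

\begin{proof}
For $w\geq e$ we have $\Rlim L_w=(\Gamma_*\cF)_w$, and $T_w$ is its truncation in degrees $<\delta$. Hence $Q\geq\delta$.

By Lemma \ref{lem:local}(i), $\overline M$ is acyclic at all levels.
If $w>e+n$, then all the weights $w-p$ in \eqref{eq:koszul} are at least $e$. So $\overline L_w=\overline M_w$ is acyclic.

If $w\leq e+n$, then the piece with $p=n+1$ vanishes for $L$, because $w-n-1<e$.
The other pieces involve $L_{w-p}$ with $p\leq n$ and $w-p\leq e+n$.
In these weights $T$ is acyclic by \eqref{eq:e}, so $L_{w-p}\cong Q_{w-p}\geq\delta$. Therefore $\overline L_w\geq\delta-n$.

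Finally \eqref{eq:koszul} gives $\overline Q\geq\delta-n-1$.
Since $\overline T$ is an extension of $\overline L$ by $\overline Q[-1]$, we get $\overline T\geq\delta-n$.
\end{proof}

\begin{lem}\label{lem:window}
The map $L\otimes_PL'\to M\otimes_PM'$ is a quasi-isomorphism in weight $d$, at all levels.
\end{lem}

\begin{proof}
The quotient $M'/L'$ is the increasing union of the subcomplexes $M'_{\geq b}/L'$, for $b<e$.
Each of these is a finite extension of complexes on which the $x_i$ act by zero.
Since $\overline M$ is acyclic, so is $M\otimes_P(M'/L')$.

In the same way, $\big((M/L)\otimes_PL'\big)_d$ is a filtered colimit of finite extensions of the complexes $M_w\otimes_\kk\overline{L'}_{d-w}$ with $w<e$.
By \eqref{eq:e} we have $d-w>e+n$, so these are acyclic by Lemma \ref{lem:bounds}.
\end{proof}

By Lemma \ref{lem:window} it remains to consider the cone of $T\otimes_PT'\to L\otimes_PL'$.
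It is an extension of $Q\otimes_PL'$ by $T\otimes_PQ'$.
By Lemmas \ref{lem:tor} and \ref{lem:bounds} these two towers are admissible, and
$$
T\otimes_PQ'\geq(\delta-n)+\delta'=s\,,\qquad Q\otimes_PL'\geq\delta+(\delta'-n)=s\,.
$$
This proves the proposition.
\end{proof}

\subsection{Splitting off the diagonal}

Let $y\in Y$ be a closed point, and $\fp\subset A$ its homogeneous prime ideal.
Choose $x_0,\dots,x_n$ so that the center of the projection misses both $Z$ and the embedded tangent space at $y$.
Then $Z\to\PP^n$ is finite, and \'etale at $y$. Hence $P\to A$ is \'etale at $\fp$.

Put $B=A\otimes_\kk A$, graded by total weight.
Multiplication is a morphism $\mu:A\otimes_PA\to A$ in the derived category $\mathbf D(B)$ of graded $B$-modules.

\begin{lem}\label{lem:different}
There are a homogeneous element $f\in A\smallsetminus\fp$, say of weight $t$, and a morphism $\gamma:A(-t)\to A\otimes_PA$ in $\mathbf D(B)$, such that $\mu\circ\gamma$ is multiplication by $f$.
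\end{lem}

\begin{proof}
Let $C$ be the cone of $\mu$. Its cohomology is bounded and finitely generated, since $P$ is regular and $A$ is finite over $P$.
Let $\fq\subset B$ be the inverse image of $\fp$ under multiplication.
Since $P\to A$ is flat at $\fp$, the higher $\Tor^P(A,A)$ vanish at $\fq$.
Since it is unramified at $\fp$, the diagonal is open in the fiber product near $\fq$. Hence $C_\fq=0$.

The graded $B$-module $\bigoplus_t\Hom_{\mathbf D(B)}(A(-t),C)$ is an $A$-module. Its formation commutes with localization, so it vanishes at $\fp$.
Therefore the canonical morphism $A\to C$ is killed by a homogeneous element $f\notin\fp$.
This says that multiplication by $f$ lifts along $\mu$.
\end{proof}

\begin{lem}\label{lem:limit}
The cup products induce an isomorphism $\Rlim\,(M\otimes_AM')\cong\Gamma_*(\cF\otimes\cG)$.
\end{lem}

\begin{proof}
On quasi-coherent complexes on $Z$, the functor $\Gamma_*$ is the direct image along the open embedding of the punctured cone into $\operatorname{Spec}A$.
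By the projection formula it commutes with tensor products. Thus
$$
\Gamma_*\cF_j\otimes_A\Gamma_*\cG_j=\Gamma_*\big(\cF_j\otimes_{\cO_Y}\cG_j\big)
=\Gamma_*\big(\cF\otimes\cG\otimes(\cO_{X_j}\otimes_{\cO_Y}\cO_{X_j})\big)\,.
$$
For fixed $j$ and $p>0$, the system $\big(\Tor_p^{\cO_Y}(\cO_{X_j},\cO_{X_l})\big)_l$ is pro-zero by the Artin--Rees lemma.
Hence so is the system $\big(\Tor_p^{\cO_Y}(\cO_{X_j},\cO_{X_j})\big)_j$, and it vanishes for $p>n$.
In the limit we may therefore replace $\cO_{X_j}\otimes_{\cO_Y}\cO_{X_j}$ by $\cO_{X_j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kunneth}]
Let $D$ be the cone of $T\otimes_\kk T'\to M\otimes_\kk M'$, a tower in $\mathbf D(B)$. Put
$$
C_P=D\otimes_B(A\otimes_PA)\,,\qquad C_A=D\otimes_BA\,.
$$
Then $C_P$ is the cone in Proposition \ref{prop:poly}, so $H^i(\Rlim C_P)=0$ for $i<s$.
By Lemma \ref{lem:limit}, $\Rlim C_A$ is the cone of the cup product $T\otimes_AT'\to\Gamma_*(\cF\otimes\cG)$.

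Tensoring the morphisms of Lemma \ref{lem:different} with $D$ shows that multiplication by $f$ on the tower $C_A$ factors through $C_P$.
Hence $f$ kills $H^i(\Rlim C_A)$ for $i<s$.
Since $f$ does not vanish at $y$, the theorem follows by passing to stalks.
\end{proof}

\section{Integration}\label{sec:integration}

We now apply Theorem \ref{thm:kunneth} twice: to the pair $(\cO_\fY,\cO_\fY)$, and to the pair $(\cF,\cF^\vee)$.
In this section $x$ is a closed point of $X$, and we write $R=\cO_{Y,x}$ and $S=\cO_{\fY,x}$.

\subsection{The van Est theorem}

\begin{prop}\label{prop:unit}
Assume $v\geq0$. The unit $R\to(\Psi\cO_\fY)_x$ is bijective on $H^i$ for $i\leq v$.
\end{prop}

\begin{proof}
Write $\Phi=(\Phi\cO_\fY)_x$. Since $0\leq v<m$, the unit factors through a map $u:R\to\Phi$, and it suffices to prove the statement for $u$.
The composite $\epsilon\circ u$ is the inclusion $R\to S$, so $u$ is injective on cohomology.

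Let $h\in H^i(\Phi)$ with $i\leq v$.
The classes $h\otimes1$ and $1\otimes h$ in $H^i(\Phi\otimes_R\Phi)$ have the same image under the cup product.
By the injectivity in Theorem \ref{thm:kunneth}, they are equal.
Applying $\id\otimes\epsilon$ and using that $S$ is flat over $R$, we get
$$
h\otimes1=1\otimes\epsilon(h)\qquad\text{in}\quad H^i(\Phi\otimes_RS)=H^i(\Phi)\otimes_RS\,.
$$
The right hand side lies in the image of $H^i(u)\otimes_RS$.
So the class of $h$ in the cokernel of $H^i(u)$ dies after tensoring with $S$. It is zero by faithful flatness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanest}]
Let $\Delta(E)$ be the cone of $\varinjlim_U\RG(U,E)\to\RG(\fY,\widehat E)$.
We must show that $H^i\Delta(E)=0$ for $i\leq v$.

First let $E=\cO(d)$, and let $C$ be the cone of the unit $\cO_Z\to\Psi\cO_\fY$.
By Lemma \ref{lem:local}(ii), $\Delta(E)=\varinjlim_U\RG(U,C(d))$.
By Proposition \ref{prop:unit}, for $q\leq v$ the quasi-coherent sheaf $\cH^q(C)$ has zero stalks at the closed points of $X$.
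It is therefore a filtered union of coherent sheaves whose supports miss $X$.
Cohomology commutes with filtered colimits, so $\varinjlim_UH^p(U,\cH^q(C)(d))=0$ for all $p$.
The hypercohomology spectral sequence gives the claim.

A general $E$, defined on a quasi-projective $U$, fits in an exact sequence of vector bundles $0\to E\to L\to E'\to0$ in which $L$ is a sum of line bundles $\cO(d)$.
For $i\leq v$ we have $H^i\Delta(L)=0$, so $H^i\Delta(E)$ is a quotient of $H^{i-1}\Delta(E')$.
Since $H^i\Delta$ vanishes on all vector bundles for $i<-1$, we conclude by induction on $i$.
\end{proof}

A perfect complex of amplitude $\geq-a$ on $U$ is represented by a bounded complex of vector bundles in degrees $\geq-a$. We thus obtain the following.

\begin{cor}\label{cor:complexes}
Assume $v\geq0$. If $E$ is a perfect complex of amplitude $\geq-a$ on a neighborhood of $X$, then $\varinjlim_UH^i(U,E)\to H^i(\fY,\widehat E)$ is bijective for $i\leq v-a$. \qed
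\end{cor}

\begin{rem}\label{rem:connected}
Taking $i=0$ and $E=\cO$ shows that $H^0(\fY,\cO)$ is a domain. So $X$ is connected whenever $v\geq0$.
This contains the equidimensional case of Hartshorne's conjecture \cite[Chapter III, \S4]{H2} that subvarieties with ample normal bundles meet when their dimensions add up to at least $n$.
\end{rem}

\subsection{Global generation}

The next theorem is an analogue of Serre's Theorem A on $\fY$.

\begin{thm}\label{thm:A}
Let $\cF$ be a perfect complex on $\fY$ of amplitude in $[-a,0]$, with $0\leq a<v$.
Then there are a finite sum $L$ of line bundles $\cO_\fY(d)$ and a morphism $L\to\cF$ which is surjective on $\cH^0$.
\end{thm}

\begin{proof}
The dual $\cF^\vee$ has amplitude $\geq0$, so Theorem \ref{thm:kunneth} applies to $\cG=\cF^\vee$ with $s=v-a\geq1$.
In particular the cup product is surjective on $H^0$.
The identity of $\cF$ is a class in $H^0(\fY,\cF\otimes\cF^\vee)$. Its image in $H^0\big(\Psi(\cF\otimes\cF^\vee)_x\big)$ lifts to a class
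$$
\xi\in H^0\big((\Phi\cF)_x\otimes_R(\Phi\cF^\vee)_x\big)\,.
$$
We apply the evaluation map \eqref{eq:eval} to the second factor. Since $\cF_x$ is perfect over $S$, we get an element
$$
\sigma\in H^0\big((\Phi\cF)_x\otimes_R\cF_x^\vee\big)=\Hom_{\mathbf D(S)}\big(\cF_x,(\Phi\cF)_x\otimes_RS\big)\,.
$$
Let $\epsilon_S:(\Phi\cF)_x\otimes_RS\to\cF_x$ be the $S$-linear extension of $\epsilon$.
The composite $\epsilon_S\circ\sigma$ is obtained by evaluating both factors of $\xi$.
Evaluation is compatible with cup products, so this composite is the identity of $\cF_x$.
Hence
$$
H^0\big((\Phi\cF)_x\big)\otimes_RS\longrightarrow\cH^0(\cF)_x
$$
is surjective.

Now $H^0((\Phi\cF)_x)$ is the stalk of the sheaf associated with $\bigoplus_dH^0(\fY,\cF(d))$.
So finitely many morphisms $\cO_\fY(-d)\to\cF$ generate the coherent sheaf $\cH^0(\cF)$ at $x$, and hence near $x$.
Finitely many such open sets cover $X$.
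\end{proof}

\subsection{Representations integrate}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $F$ and $F'$ have amplitude in $[-a,0]$ on some $U$, then $F^\vee\otimes F'$ has amplitude $\geq-a$.
Corollary \ref{cor:complexes} with $i=0$ shows that completion is fully faithful.
It remains to show that every $\cF$ of amplitude in $[-a,0]$ is a completion. We use induction on $a$.

If $a=0$, then $\cF$ is a vector bundle.
By Theorem \ref{thm:A} it is a quotient of a sum $L$ of line bundles $\cO_\fY(d)$.
The kernel is again a vector bundle, so we obtain a presentation $L'\to L\to\cF\to0$ of the same kind.
By Theorem \ref{thm:vanest} the map $L'\to L$ is defined on some $U$. Its cokernel $F$ on $U$ has completion $\cF$.
By faithful flatness $F$ is locally free at the points of $X$, hence on a smaller neighborhood.

If $a\geq1$, choose $L\to\cF$ as in Theorem \ref{thm:A}, and complete it to a distinguished triangle
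$$
\cF'\longrightarrow L\longrightarrow\cF\overset{+1}{\longrightarrow}\,.
$$
Tensoring with residue fields shows that $\cF'$ has amplitude in $[-a+1,0]$.
By induction $\cF'=\widehat{F'}$, with $F'$ of the same amplitude on some $U$.
By full faithfulness the morphism $\cF'\to L$ is defined on a smaller neighborhood.
Its cone there has amplitude in $[-a,0]$ and completion $\cF$.
\end{proof}

\begin{exa}[The bound is optimal]\label{exa:sharp}
Let $V$ be a stable bundle of rank $m\geq1$ and degree $2m+1$ on an elliptic curve, and let $X$ be the projective bundle of its rank one quotients.
For every effective divisor $D$ of degree $2$, the bundle $V(-D)$ is stable of positive degree, so $H^1(V(-D))=0$.
Hence $\cO_X(1)$ is very ample. Since $h^0(V)=2m+1$, it embeds $X$ in $\PP^{2m}$, and so in $Y=\PP^{m+r}$ for every $r\geq m$.
The normal bundle is a quotient of $T_Y|_X$, hence ample.

Pull back to $X$ a line bundle of order $2$ from the curve.
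It is associated with an \'etale double cover, and such a cover extends uniquely to each $X_j$. So it extends to a line bundle on $\fY$.
This line bundle is not algebraic. Indeed every line bundle on $U$ is some $\cO(d)$, and none of these restricts to a nontrivial torsion bundle on $X$.
\end{exa}

\section{Applications}\label{sec:appl}

In this section we assume $v\geq1$. In particular $m\geq2$, and $m\geq3$ unless $X$ is a divisor.

\subsection{Morphisms and formal subschemes}

\begin{proof}[Proof of Theorem \ref{thm:maps}]
For (i), embed $W$ equivariantly as a locally closed subscheme of a finite dimensional representation $V$ of $\GL_\rho$.
Write $W=W_1\smallsetminus W_2$, with $W_1$ and $W_2$ closed and invariant in $V$.
An object of $\cS(\fY)=\varprojlim\cS(X_j)$ is a vector bundle $\cE$ of rank $\rho$, together with a section of the associated bundle $V(\cE)$ which factors through $W_1(\cE)$ and avoids $W_2(\cE)$.

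By Theorem \ref{thm:main} the bundle and the section come from a pair $(E,\sigma)$ on some $U$.
The ideal of $\sigma^{-1}(W_1(E))$ has zero completion, so it vanishes near $X$.
The closed set $\sigma^{-1}(W_2(E))$ misses $X$.
After shrinking $U$ we therefore have an object of $\cS(U)$.
An isomorphism between two objects is an isomorphism of bundles matching the sections, so full faithfulness also follows from Theorem \ref{thm:main}.

For (ii), let $\fW$ be the formal subscheme.
By the Auslander--Buchsbaum formula its ideal has local projective dimension at most $c-1<v$.
By Theorem \ref{thm:A} this ideal is generated by finitely many sections of line bundles $\cO_\fY(d)$.
By Theorem \ref{thm:vanest} these sections are defined on some $U$, where they cut out a subscheme with completion $\fW$.
\end{proof}

Taking the target to be a quasi-projective variety, we see that the Lie algebroid determines a Zariski neighborhood.

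\begin{cor}\label{cor:germ}
Let $X'\subset Y'$ be a second pair satisfying our hypotheses. Every isomorphism $\fY\cong\fY'$ extends to an isomorphism between neighborhoods of $X$ in $Y$ and of $X'$ in $Y'$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:maps}(i), the isomorphism and its inverse extend to morphisms defined near $X$ and $X'$.
By uniqueness, their composites are the identity on smaller neighborhoods.
\end{proof}

\subsection{Obstructions}

Let $X$ be smooth. A \emph{linearization of order $j$} is an isomorphism between $X_j$ and the $j$-th infinitesimal neighborhood of the zero section in $N$, inducing the identity on $X$ and on its normal bundle.
By \cite[Section 5.3]{CCT}, the obstructions to extending a linearization from order $j-1$ to order $j$ are the classes of a higher anchor and of a higher bracket of $N[-1]$. They lie in
\begin{equation}\label{eq:obs}
H^1(X,T_X\otimes\bS^jN^\vee)\qquad\text{and}\qquad H^1(X,N\otimes\bS^jN^\vee)\,.
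\end{equation}

\begin{cor}\label{cor:tubular}
Let $X$ be smooth. There is an integer $l$, depending only on $X$ and $N$, with the following property.
If there is a linearization of order $l$, then a Zariski neighborhood of $X$ in $Y$ is isomorphic to a Zariski neighborhood of the zero section in $N$.
\end{cor}

\begin{proof}
Since $m\geq2$, Lemma \ref{lem:finite} gives an $l\geq1$ such that the groups \eqref{eq:obs} vanish for $j>l$.
The linearization then extends to all orders, and we apply Corollary \ref{cor:germ}.
\end{proof}

The same argument applies to Griffiths's extension problem for bundles. Here $X$ may be singular.

\begin{cor}\label{cor:ext}
Assume $m\geq3$, and let $E$ be a vector bundle on $X$.
There is an integer $l$, depending only on $X$, $N$ and $E$, such that every extension of $E$ to $X_l$ extends to a vector bundle on a Zariski neighborhood of $X$.
Any two such extensions of the same bundle on $X_l$ are isomorphic near $X$.
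\end{cor}

\begin{proof}
By Lemma \ref{lem:finite} we can choose $l$ such that $H^i(X,E^\vee\otimes E\otimes\bS^jN^\vee)=0$ for $i=1,2$ and $j>l$.
The group with $i=2$ contains the obstruction to extending a bundle from $X_{j-1}$ to $X_j$.
The group with $i=1$ contains the obstruction to extending an isomorphism.
So the extension to $\fY$ exists and is unique up to isomorphism, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{rem}
For $E=N$, the obstruction at $j=1$ is the class of Arinkin and C\u ald\u araru \cite{AC}, which governs the formality of the derived self-intersection.
By Corollary \ref{cor:ext} it is the first of a finite sequence of obstructions to extending $N$ to a Zariski neighborhood.
\end{rem}

\subsection{Lefschetz theorems}

Once $\mathrm{Leff}(Y,X)$ is known, Grothendieck's arguments \cite{SGA2} apply in the usual way.

\begin{cor}\label{cor:pi1}
Finite \'etale covers of $X$ extend to a neighborhood of $X$, uniquely after shrinking. If $X$ is smooth, so do vector bundles with flat connection.
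If moreover $Y$ is projective and $X$ meets every divisor of $Y$, then $\pi_1^{\text{\'et}}(X)\to\pi_1^{\text{\'et}}(Y)$ is an isomorphism.
\end{cor}

\begin{proof}
Both kinds of objects extend uniquely from $X$ to $\fY$: covers by the topological invariance of the \'etale site, and flat bundles because they are crystals in characteristic zero.
A cover is a vector bundle with a commutative algebra structure of invertible discriminant.
A flat bundle is a vector bundle with a splitting of its first jet sequence whose curvature vanishes.
In both cases the data are morphisms of vector bundles, subject to equations and open conditions. So they integrate by Theorem \ref{thm:main}.

Under the last hypotheses the complement of every $U$ has codimension at least $2$ in $Y$.
Hence $\pi_1^{\text{\'et}}(U)=\pi_1^{\text{\'et}}(Y)$ by purity of the branch locus.
\end{proof}

Following Ottem \cite[Theorem 5.4]{O}, a smooth subvariety $X$ of a smooth projective variety $Y$ is \emph{ample} if $N$ is ample and $Y\smallsetminus X$ has cohomological dimension $r-1$.
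For such subvarieties the Lefschetz theorem holds with rational coefficients, but it can fail with integral coefficients \cite{O,dFL}.
When $v\geq1$, Corollary \ref{cor:pi1} and the next statement give integral results.

\begin{cor}\label{cor:pic}
Let $\kk=\mathbb C$, let $Y$ be projective, and let $X$ be a smooth ample subvariety with $m\geq3$ and $m>r$. Then $\Pic(Y)\to\Pic(X)$ is an isomorphism.
\end{cor}

\begin{proof}
By \cite[Section 5]{O}, $X$ meets every divisor, and for $i<m$ the maps
$$
H^i(Y,\mathbb Q)\to H^i(X,\mathbb Q)\qquad\text{and}\qquad H^i(Y,\cO_Y)\to H^i(\fY,\cO_\fY)
$$
are bijective.
By Hodge theory $H^i(\fY,\cO_\fY)\to H^i(X,\cO_X)$ is then bijective for $i\leq2$. Hence $H^1(\fY,\widehat\cI)=H^2(\fY,\widehat\cI)=0$.
The logarithm identifies $\widehat\cI$ with the kernel of $\cO_\fY^\times\to\cO_X^\times$, so $\Pic(\fY)=\Pic(X)$.
By Theorem \ref{thm:main}, $\Pic(\fY)=\varinjlim_U\Pic(U)$.
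This equals $\Pic(Y)$, because the complement of every $U$ has codimension at least $2$.
\end{proof}

\begin{rem}
Our results integrate objects over a formal neighborhood which is already known to lie in an algebraic variety.
The analogue of Lie's third theorem would say that every abstract smooth formal thickening of $X$, with $N$ ample and $v\geq1$, lies in one.
The method of this paper needs the projection to $\PP^n$ from the start, and does not settle that question.
\end{rem}

\end{document}
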